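\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\re}{\mathfrak{R}}
\newcommand{\im}{\mathfrak{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{Asymptotic formulas for mixed zeta moments: the case of degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally an asymptotic formula, with a power saving, for
$\int_0^T\zeta(\frac12+it)^3\zeta(\frac12-it)^2dt$. This moment lies between the fourth moment of Ingham (1926) and the sixth moment, which remains open. Our result confirms in this case the predictions of Keating and Snaith and of Conrey, Farmer, Keating, Rubinstein and Snaith, including shifts and all lower order terms. As an application, we evaluate the fifth power moment of $\zeta$ at the Gram points. The main point is that the functional equation makes the five factors symmetric and forces the product of their lengths to be of size $T^2$. The shortest one then has length $O(T^{2/5})$, which is small enough to serve as a level in the Kuznetsov formula.
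\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

The mixed moments of the Riemann zeta function are
\[
M_{a,b}(T)=\int_0^T\zeta(\half+it)^a\,\zeta(\half-it)^b\,dt,
\]
where $a\ge b\ge0$ are integers. Thus $M_{k,k}$ is the usual $2k$th moment. The cases $b\le1$ are classical, and $M_{2,2}$ was evaluated by Ingham \cite{Ing26}. This article deals with the next case, $M_{3,2}$.

For $\bs=(s_1,\dots,s_5)\in\CC^5$ and $J\subset\{1,\dots,5\}$, put $s_J=\sum_{\mu\in J}s_\mu$, and let $J^c$ be the complement of $J$. For $|J|=2$ and $x>0$, define
\begin{align*}E_J(\bs)&=\prod_p\Big(1-p^{s_J-s_{J^c}-2}\sum_{j\notin J}p^{s_j}+p^{s_J-s_{J^c}-3}\sum_{\mu\in J}p^{s_\mu}\Big),\\
Z_J(\bs)&=E_J(\bs)\prod_{\mu\in J}\prod_{j\notin J}\zeta(1+s_j-s_\mu),\qquad\qquad
\cZ(\bs;x)=\sum_{|J|=2}x^{-s_J}Z_J(\bs).
\end{align*}
The poles of the ten terms cancel, and $\cZ(\mathbf 0;x)=Q(\log x)$ for a real polynomial $Q$ of degree $6$ (Lemma \ref{holo}). Its leading coefficient is
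\[
\mathfrak c=\frac{5}{6!}\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big).
\]
A \emph{$(T,\Omega)$-weight} is a smooth function $w$ supported in $[T/2,4T]$ such that
\[
\int|w^{(j)}(t)|\,dt\ll_j(\Omega/T)^{j-1}\qquad(j\ge1).
\]
An example is the indicator function of $[T,2T]$, smoothed on the scale $T/\Omega$. Throughout, $\theta=7/64$ is the exponent of Kim and Sarnak towards Selberg's eigenvalue conjecture. The general formula is the following.

\begin{theo}\label{weighted}
Let $T$ be large, let $1\le\Omega\le T^{1/5}$, and let $w$ be a $(T,\Omega)$-weight. Let $\ba\in\CC^5$ satisfy $|\re\alpha_j|\le1/\log T$ and $|\im\alpha_j|\le1$ for all $j$. Then, for every $\eps>0$,
\begin{multline*}
\int w(t)\prod_{j=1}^3\zeta(\half+\alpha_j+it)\prod_{j=4}^5\zeta(\half-\alpha_j-it)\,dt\\
=\int w(t)\Big(\frac t{2\pi}\Big)^{\alpha_4+\alpha_5}\cZ\Big(\ba;\frac t{2\pi}\Big)dt+O\Big(T^{\frac9{10}+\eps}\big(\Omega^{\frac12}+T^{\frac{2\theta}5}\big)\Big).
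\end{multline*}
The implied constant depends only on $\eps$ and on the constants in the definition of $w$.
\end{theo}

The dependence on $\Omega$ is good enough to remove the weight:

\begin{theo}\label{sharp}
For $T\ge2$ and every $\eps>0$,
\[
\int_0^T\zeta(\half+it)^3\,\zeta(\half-it)^2\,dt=\int_0^TQ\Big(\log\frac t{2\pi}\Big)dt+O_\eps\big(T^{\frac{54}{55}+\eps}\big).
\]
In particular, $M_{3,2}(T)\sim\mathfrak c\,T\log^6T$.
\end{theo}

Let $\vartheta$ be the Riemann--Siegel theta function. The Gram points $t_n>7$, $n\ge0$, are given by $\vartheta(t_n)=n\pi$, and $\zeta(\frac12+it_n)$ is real.

\begin{theo}\label{gram}
There is a polynomial $Q^*$ of degree $7$, with leading coefficient $\mathfrak c/\pi$, such that for $T\ge2$ and every $\eps>0$,
\[
\sum_{t_n\le T}\zeta(\half+it_n)^5=T\,Q^*(\log T)+O_\eps\big(T^{\frac{54}{55}+\eps}\big).
\]
\end{theo}

We add a few comments on these statements.

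(i) The main term in Theorem \ref{weighted} is the one given by the recipe of \cite{CFKRS05}. The random matrix model of Keating and Snaith \cite{KS00} predicts for $M_{a,b}$ the factor $G(a+1)G(b+1)/G(a+b+1)$, where $G$ is the Barnes function. For $M_{2,2}$, $M_{3,2}$ and $M_{3,3}$, this factor equals $2/4!$, $5/6!$ and $42/9!$ respectively. To our knowledge, Theorem \ref{sharp} is the first evaluation of a moment $M_{a,b}$ with $b\ge2$ and $a+b>4$.

(ii) All the moments of degree at most five of the curve $t\mapsto\zeta(\frac12+it)$ are now known. For instance (see Section \ref{sec-gram}),
\begin{equation}\label{realpart}
\int_0^T\big(\re\,\zeta(\half+it)\big)^5dt\sim\frac58\,\mathfrak c\,T\log^6T.
\end{equation}

(iii) With $\Omega=1$ and a dyadic partition of unity, Theorem \ref{weighted} covers the exponential weights of Titchmarsh: as $\delta\to0^+$,
\[
\int_0^\infty\zeta(\half+it)^3\zeta(\half-it)^2e^{-\delta t}dt=\int_0^\infty Q\Big(\log\frac t{2\pi}\Big)e^{-\delta t}dt+O_\eps\big(\delta^{-\frac{151}{160}-\eps}\big).
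\]

(iv) We do not reach the sixth moment, and we prove no new upper bound for $\int_0^T|\zeta(\frac12+it)|^5dt$. The bound $O(T^{1+\eps})$ is not known for this last integral, which is why the dependence on $\Omega$ matters in Theorem \ref{weighted}. In our proof, the error term is roughly $T^{1/2}$ times the level at which the Kuznetsov formula is applied. The level is $O(T^{2/5})$ for $M_{3,2}$, but it could be as large as $T^{2/3}$ for $M_{4,2}$ and $T$ for $M_{3,3}$.

\subsection{Previous works and motivation}

\subsubsection{Beyond the fourth moment}
Conrey and Ghosh \cite{CG98} conjectured the asymptotic behaviour of $M_{3,3}$, with the constant $42$. Darses and Najnudel \cite{DN23} expressed a weighted version of $M_{3,3}$ exactly as a double integral of three Eisenstein series, plus small remainders. Their formula extends those of Titchmarsh for the second and fourth moments. It led us to ask whether some moment beyond the fourth can actually be evaluated.

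The twelfth moment of Heath-Brown \cite{HB78} gives $M_{3,3}(T)\ll T^{5/4+\eps}$, and de Faveri and Pandey \cite{dFP26} recently lowered the exponent to $5/4-1/60$. In the other direction, Wang \cite{Wan26} obtained a lower bound with the constant $41.80$ in place of $42$, following Durkan and Page \cite{DP26} and others. Wang's argument, like ours, uses the symmetry between the factors that comes from the functional equation.

At the Gram points, the first moment goes back to Titchmarsh \cite{Tit34}. The second is evaluated in \cite{KSt11} and the third in \cite{KKS13}. See \cite{HK26} for the random matrix side. We know of no earlier formula for a power higher than the fourth.

\subsubsection{Twisted fourth moments, and fifth moments in other families}
The use of Kloosterman sums of varying level in this subject is due to Deshouillers and Iwaniec \cite{DI82a,DI82b} and was refined by Watt \cite{Wat95}. Hughes and Young \cite{HY10}, and then Bettin, Bui, Li and Radziwi\l\l\ \cite{BBLR20}, evaluated the fourth moment twisted by Dirichlet polynomials. For a single polynomial, the error term in \cite[Theorem 1.3]{BBLR20} allows lengths up to $T^{1/3-\eps}$, whereas we need $T^{2/5}$.

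The works closest to ours in technique are those of K\i ral and Young \cite{KY21} and Khan \cite{Kha20}, who proved upper bounds for fifth moments of modular $L$-functions; see also Blomer and Khan \cite{BK19}. The chain of transformations in Section \ref{sec-kloos}, namely Poisson summation in three variables followed by the Kuznetsov formula, is of the same type as theirs. To extract the main term, we replace an additive character by its mean over reduced residues, as in the work of Conrey, Ghosh and Gonek \cite{CGG98}. What we add is the observation that, for $M_{3,2}$, ordering all five lengths leaves a power of $T$ to spare in every range, together with the evaluation of the resulting main terms.

\subsection{Additional notations and standard estimates}

We write $e(x)=e^{2\pi ix}$. Euler's function is $\varphi$, the $k$-fold divisor function is $d_k$, and $S(m,n;c)$ is the Kloosterman sum. The Mellin transform of $V$ is $\widetilde V(s)=\int_0^\infty V(x)x^{s-1}dx$.

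We fix a small $\eps>0$, and write $X\prec Y$ if $X\ll T^{O(\eps)}Y$, with an absolute constant in the exponent. The letter $B$ stands for an arbitrarily large constant. Implied constants may depend on $\eps$ and $B$. A quantity is \emph{negligible} if it is $O(T^{-B})$. A \emph{bump at scale $N$} is a smooth function $V$, supported where $x\asymp N$, with $x^jV^{(j)}(x)\ll_j1$.

The functional equation is $\zeta(s)=\chi(s)\zeta(1-s)$, and $\chi(\frac12-it)=e^{2i\vartheta(t)}$. We use Stirling's formula and the Weyl bound $\zeta(\sigma+it)\ll(1+|t|)^{1/6+\eps}$, for $|\sigma-\frac12|\ll1/\log(2+|t|)$ and $\sigma\le 3/4$, without further reference (see \cite{Tit86}).

From now on, $T$ is large, $1\le\Omega\le T^{1/5}$, $w$ is a $(T,\Omega)$-weight, and $f(x)=w(2\pi x)$. We have $w^{(j)}\ll_j(\Omega/T)^j$ for $j\ge0$. Integration by parts gives, for bounded $\sigma$,
\begin{equation}\label{mellinf}
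\widetilde f(\sigma+ir)\ll T^\sigma(1+|r|)^{-1}(1+|r|/\Omega)^{-B}.
\end{equation}

\subsection{Outline}
In Section \ref{sec-main}, we localize the five factors dyadically and apply the functional equation to the longest one. This gives a sum of additive characters, and we show that its mean over reduced residues is the predicted main term.

In Section \ref{sec-kloos}, we bound the difference between this sum and its mean. The three theorems are deduced in Section \ref{sec-proofs}.

\section{The function $\cZ$ and the main terms}\label{sec-main}

\subsection{Analytic continuation of $\cZ$}

Let $\mathcal T$ be the tube $\{\bs:|\re s_j|\le1/10\text{ for all }j\}$.

\begin{lemm}\label{holo}
For $x\ge1$, the function $\cZ(\cdot\,;x)$ is symmetric and holomorphic in a neighborhood of $\mathcal T$, and $\cZ(\bs;x)\ll x^{2/5}(1+|\bs|)^6$ on $\mathcal T$. Moreover $\cZ(\mathbf 0;x)=Q(\log x)$, where $Q$ is a real polynomial of degree $6$ with leading coefficient $\mathfrak c$.
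\end{lemm}

\begin{proof}
If $|\re s_j|<1/5$ for all $j$, the factors of $E_J$ are $1+O(p^{-6/5})$. In this region the function $\cZ(\bs;x)\prod_{\mu<\nu}(s_\mu-s_\nu)$ is therefore holomorphic. It is antisymmetric, so it vanishes on each hyperplane $s_\mu=s_\nu$. Hence $\cZ$ is holomorphic.

For $\bs\in\mathcal T$, the value $\cZ(\bs;x)$ is the mean of $\cZ(\bs+\lambda(1,2,3,4,5);x)$ on a circle $|\lambda|=\lambda_0$. We can choose $\lambda_0\in[1/200,1/100]$ so that the circle stays at distance $\gg1$ from the at most ten values of $\lambda$ where two coordinates coincide. Bounding each term on this circle gives the stated estimate.

Near the origin, $Z_J=G_J/D_J$, where $D_J(\bs)=\prod_{\mu\in J,\,j\notin J}(s_j-s_\mu)$, the function $G_J$ is holomorphic, and $G_J(\mathbf 0)=\prod_p(1-3p^{-2}+2p^{-3})=6!\,\mathfrak c/5$. Fix a real $\bs$ with distinct coordinates. Then $\cZ(\mathbf 0;x)$ is the coefficient of $\lambda^6$ in
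\[
\sum_JD_J(\bs)^{-1}G_J(\lambda\bs)\,e^{-\lambda s_J\log x}.
\]
This is a real polynomial in $\log x$ of degree at most $6$, and the coefficient of $\log^6x$ is $\frac{\mathfrak c}5\sum_Js_J^6/D_J(\bs)$. With $\Pi(z)=\prod_j(z-s_j)$, we have
\[
\sum_J\frac{s_J^6}{D_J(\bs)}=-\frac12\sum_{\mu,\nu}\frac{(s_\mu+s_\nu)^6(s_\mu-s_\nu)^2}{\Pi'(s_\mu)\Pi'(s_\nu)}.
\]
Now $\sum_\mu s_\mu^m/\Pi'(s_\mu)$ is $0$ for $0\le m<4$ and $1$ for $m=4$. So only the monomial $s_\mu^4s_\nu^4$ contributes, and the sum is $-\frac12(15-40+15)=5$.
\end{proof}

\subsection{Dyadic localization}

We compare the two symmetric functions
\[
I(\bs)=\int w(t)\,\chi(\half-it)^2\prod_{j=1}^5\zeta(\half+s_j+it)\,dt,\qquad
M(\bs)=\int w(t)\,\cZ\Big(\bs;\frac t{2\pi}\Big)dt.
\]
Both are holomorphic near $\mathcal T$, and are $O(T^6(1+|\bs|)^6)$ on $\mathcal T$. A \emph{box} is a tuple $\bV=(V_1,\dots,V_5)$ of bumps at scales $N_1,\dots,N_5\in[T^{-71},T^{71}]$. For $F=I$ or $F=M$, set
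\[
F[\bV]=\frac1{(2\pi i)^5}\int_{\re s_1=\dots=\re s_5=0}F(\bs)\prod_{j=1}^5\widetilde V_j(s_j)\,ds_j.
\]

\begin{lemm}\label{local}
For $\ba$ as in Theorem \ref{weighted}, there is a family of $O(\log^5T)$ boxes such that
\[
I(\ba)-M(\ba)=\sum_{\bV}\big(I[\bV]-M[\bV]\big)+O(1).
\]
\end{lemm}

\begin{proof}
Let $\eta$ be a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The only pole of $\widetilde\eta$ is a simple pole at $0$, with residue $1$, and $\widetilde\eta$ decays rapidly in vertical strips. Let $X\asymp T^{70}$ be a power of $2$, and put
\[
V(x)=\eta(x/X)-\eta(xX)=\sum_{X^{-1}<N\le X}\big(\eta(x/N)-\eta(2x/N)\big),
\]
where $N$ runs over powers of $2$. Then $V(x)x^{-\alpha_j}$ is a sum of $O(\log T)$ bumps, and its Mellin transform is $\widetilde\eta(s-\alpha_j)(X^{s-\alpha_j}-X^{\alpha_j-s})$.

Integrate $I-M$ against the product of these five transforms. For each $j$, move the line to $\re s_j=1/10$, and then move the part containing $X^{s_j-\alpha_j}$ to $\re s_j=-1/10$, crossing the pole $s_j=\alpha_j$. The fivefold residue is $I(\ba)-M(\ba)$. Every other term is $O(T^6X^{-1/10})=O(1)$.
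\end{proof}

Since $I$ and $M$ are symmetric, it is enough to consider boxes with
\[
N_1\ge N_2\ge N_3\ge N_4\ge N_5,
\]
and we assume this from now on. Put $K=T/N_1$. We call the box \emph{resonant} if $c_0^{-1}T^2\le N_1\cdots N_5\le c_0T^2$, where $c_0$ is a sufficiently large constant. For a resonant box,
\begin{equation}\label{sizes}
N_1\gg T^{2/5},\qquad N_5\ll T^{2/5},\qquad\frac K{N_2}\ll N_5^{1/2},\qquad\frac{K^2}{N_3N_4}\ll N_5.
\end{equation}
The third bound follows from $(N_1N_2)^2\ge N_1N_2N_3N_4\asymp T^2/N_5$. The fourth follows from $K^2/(N_3N_4)\asymp N_2N_5/N_1$.

\subsection{Reduction to additive characters}

\begin{lemm}\label{stationary}
Let $W$ be a $(T,\Omega)$-weight and let $x>0$. If $T/4\le2\pi x\le8T$, then
\[
\int W(t)\,\chi(\half-it)\,x^{-\frac12-it}dt=2\pi\,e(-x)\,W(2\pi x)+O(\Omega^2/T).
\]
Otherwise, the integral is $O(x^{-1/2}T^{-B})$.
\end{lemm}

\begin{proof}
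We have $\chi(\frac12-it)=e^{-i\pi/4}(t/2\pi e)^{it}(1+\xi(t))$, with $\xi^{(j)}(t)\ll_jt^{-1-j}$. In the second case, the derivative $\log(t/2\pi x)$ of the phase is bounded away from $0$ on the support of $W$, and each integration by parts gains a factor $\Omega/T$.

In the first case, the substitution $t=2\pi xy$ turns the integral into
\[
2\pi x^{1/2}e^{-i\pi/4}\int G(y)\,e\big(x(y\log y-y)\big)\,dy,\qquad G(y)=W(2\pi xy)\big(1+\xi(2\pi xy)\big).
\]
Here $G$ is supported in $[1/16,16]$ and $G^{(j)}\ll_j\Omega^j$. The stationary phase expansion at $y=1$ (\cite[Theorem 7.7.5]{Hor90}, with sufficiently many terms) shows that the last integral equals $x^{-1/2}e^{i\pi/4}e(-x)\big(G(1)+O(\Omega^2/T)\big)$.
\end{proof}

For a function $\psi$ of two positive integers, define
\[
\cS(\psi)=2\pi\sum_{k\ge1}\frac1k\sum_{n_2,n_3,n_4,n_5\ge1}\psi(n,k)\,f\Big(\frac nk\Big)V_1\Big(\frac n{k^2}\Big)\prod_{j=2}^5V_j(n_j),\qquad n=n_2n_3n_4n_5.
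\]
A nonzero term has $k\asymp K$ and $n\asymp KT$. So the sum vanishes unless the box is resonant. We use the two functions
\[
\psi_1(n,k)=e\Big(-\frac nk\Big),\qquad\psi_0(n,k)=\frac1{\varphi(k)}\sum_{\substack{b\bmod k\\(b,k)=1}}e\Big(-\frac{bn}k\Big).
\]

\begin{lemm}\label{additive}
For every box, $I[\bV]-\cS(\psi_1)\prec T^{5/6}+T^{3/5}\Omega^2$.
\end{lemm}

\begin{proof}
For real $u$ and $t\asymp T$, we have
\[
\chi(\half-it)\,\chi(\half+it+iu)=(t/2\pi)^{-iu}+O\big((1+u^2)/T\big).
\]
By the functional equation, we may thus replace $\chi(\frac12-it)\zeta(\frac12+s_1+it)$ by $(t/2\pi)^{-s_1}\zeta(\frac12-s_1-it)$ in $I[\bV]$. By the Weyl bound, the error is $\prec T^{5/6}$.

Move $s_1$ to $\re s_1=-1$, and the other variables to $\re s_j=1$. The poles crossed have imaginary part $-t$, so their contribution is negligible. Expanding the Dirichlet series, we are left with
\[
\sum_k\frac1k\sum_{n_2,\dots,n_5}\prod_{j=2}^5V_j(n_j)\int w(t)\,V_1\Big(\frac t{2\pi k}\Big)\chi(\half-it)\Big(\frac nk\Big)^{-\frac12-it}dt.
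\]
We apply Lemma \ref{stationary} to each integral. The main terms add up to $\cS(\psi_1)$. The error $O(\Omega^2/T)$ occurs only if $k\asymp K$ and $n\asymp KT$, and then the box is resonant. There are $\prec K^2T$ such terms, so the total error is $\prec K\Omega^2\ll T^{3/5}\Omega^2$.
\end{proof}

\subsection{The mean over reduced residues}

\begin{lemm}\label{model}
For every box, $\cS(\psi_0)-M[\bV]\prec T^{4/5}$.
\end{lemm}

\begin{proof}
By Lemma \ref{holo}, we may move the lines in $M[\bV]$ to $\re s_j=j\eps$. These lines avoid the poles of the individual terms, so $M[\bV]=\sum_{|J|=2}M_J$, where
\[
M_J=\frac{2\pi}{(2\pi i)^5}\int_{\re s_j=j\eps}\widetilde f(1-s_J)\,Z_J(\bs)\prod_{j=1}^5\widetilde V_j(s_j)\,ds_j.
\]

\emph{Boxes which are not resonant.} The function $Z_J$ depends only on the differences of the $s_j$. Hence all five lines can be translated together by any real $\sigma$. This gives
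\[
M_J\ll T^2c_1^{|\sigma|}(N_1\cdots N_5/T^2)^\sigma
\]
for some constant $c_1$. If $c_0>c_1$ and the box is not resonant, we let $\sigma\to\pm\infty$ and get $M_J=0$. Since $\cS(\psi_0)=0$ as well, we may assume from now on that the box is resonant.

\emph{The six terms with $1\notin J$.} Move $s_1$ to $\re s_1=-1/2$. No pole is crossed, because $\re s_1<\re s_\mu$ for $\mu\in J$, and $E_J$ stays absolutely convergent and bounded. Therefore $M_J\prec TN_1^{-1/2}\ll T^{4/5}$, by \eqref{sizes}.

\emph{The four terms with $1\in J$.} For $\re u>0$ and $\re v_j>1$, consider
\[
F(u;\mathbf v)=\sum_{k,n_2,\dots,n_5}\psi_0(n,k)\,k^{-u}\prod_{j=2}^5n_j^{-v_j}.
\]
The summand is multiplicative. Moreover $\psi_0(p^m,p^\ell)$ equals $1$ if $\ell\le m$, equals $-1/(p-1)$ if $\ell=m+1$, and vanishes otherwise. In particular the series converges absolutely. With $y=p^{-u}$ and $x_j=p^{-v_j}$, its Euler factor is
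\[
\frac1{1-y}\bigg(\prod_{j=2}^5\frac1{1-x_j}-y\,\frac{p-y}{p-1}\prod_{j=2}^5\frac1{1-x_jy}\bigg).
\]
It follows that $F(u;\mathbf v)=\prod_{j=2}^5\zeta(v_j)\zeta(u+v_j)\prod_pP_p$, where
\begin{align}
P_p&=\frac1{1-y}\bigg(\prod_{j=2}^5(1-x_jy)-y\,\frac{p-y}{p-1}\prod_{j=2}^5(1-x_j)\bigg)\label{Pp}\\
&=1-e_2y+e_3y(1+y)-e_4y(1+y+y^2)-\frac y{p-1}\prod_{j=2}^5(1-x_j).\nonumber
\end{align}
Here $e_m$ is the $m$th elementary symmetric function of $x_2,\dots,x_5$. For $\re u\ge\eps/2$ and $\re v_j\ge1/2$, we have $P_p=1+O(p^{-1-\eps/2})$, so the product is holomorphic and bounded.

Mellin inversion gives
\[
\cS(\psi_0)=\frac{2\pi}{(2\pi i)^6}\int_{\re s_j=j\eps}\int_{\re z=1-\frac{3\eps}2}\widetilde f(z-s_1)\,F(1-s_1-z;\,s_2+z,\dots,s_5+z)\,dz\prod_{j=1}^5\widetilde V_j(s_j)\,ds_j.
\]
Move $z$ to $\re z=1/2$. The factors $\zeta(u+v_j)=\zeta(1+s_j-s_1)$ do not depend on $z$. By \eqref{mellinf} and the Weyl bound, the new integral is $\prec T^{1/2}\Omega^{2/3}\le T^{4/5}$.

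We cross four simple poles, at $z=1-s_\mu$ for $2\le\mu\le5$. At such a pole, put $J=\{1,\mu\}$. Then $x_\mu=1/p$, $y=p^{s_1-s_\mu}$, and $x_j=p^{-1-s_j+s_\mu}$ for $j\notin J$. Since $\frac{p-y}{p-1}(1-\frac1p)=1-\frac yp$, formula \eqref{Pp} becomes
\[
P_p=\Big(1-\frac yp\Big)\frac{\prod_{j\notin J}(1-x_jy)-y\prod_{j\notin J}(1-x_j)}{1-y}=\Big(1-\frac yp\Big)\big(1-e_2'y+e_3'y(1+y)\big),
\]
where $e_m'$ refers to the three variables $x_j$ with $j\notin J$. The last factor is the Euler factor of $E_J(\bs)$, and $\prod_p(1-y/p)$ cancels $\zeta(u+v_\mu)$. So the residue is $\widetilde f(1-s_J)Z_J(\bs)$, and this pole contributes exactly $M_J$.
\end{proof}

\section{Sums of Kloosterman sums}\label{sec-kloos}

This section is devoted to the following estimate.

\begin{prop}\label{key}
For every resonant box,
\[
\cS(\psi_1)-\cS(\psi_0)\prec T^{\frac12}N_5\,\Omega^{\frac12}+T^{\frac12+\theta}N_5^{1-\frac{3\theta}2}.
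\]
\end{prop}

\subsection{The results of Deshouillers and Iwaniec}

Let $a\ge1$ be an integer. The spectrum of $\Gamma_0(a)$ consists of orthonormal bases of holomorphic and Maass cusp forms, and of the Eisenstein series. We write $\int_{(a)}d\varpi$ for the sum over the cusp forms plus the integral over the Eisenstein series.

Let $\kappa_\varpi$ be the weight of $\varpi$ if it is holomorphic, and its spectral parameter otherwise. A Maass form is \emph{exceptional} if $\kappa_\varpi$ is not real. In that case $\kappa_\varpi$ is purely imaginary, and $\theta_\varpi:=|\kappa_\varpi|\le\theta$ by \cite[Appendix 2]{Kim03}.

Let $\rho_\varpi(n)$ and $\rho^*_\varpi(n)$ be the Fourier coefficients at the cusps $\infty$ and $0$. We take the identity and the Fricke involution as scaling matrices. The coefficients are normalized as in the three sums of \cite[Theorem 2]{DI82b}; in particular, those of Maass forms include the factor $(\cosh\pi\kappa_\varpi)^{-1/2}$. The Kloosterman sums attached to this pair of cusps are the $S(l,\bar ah;c)$ with $(c,a)=1$, and their moduli are $c\sqrt a$. We use three results of \cite{DI82b}.

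\smallskip
\emph{The Kuznetsov formula} \cite[Theorem 1]{DI82b}. For $\phi\in C_c^\infty(0,\infty)$ and $l,h\ge1$,
\begin{equation}\label{kuz}
\sum_{(c,a)=1}\frac{S(l,\pm\bar ah;c)}{c\sqrt a}\,\phi\Big(\frac{4\pi\sqrt{lh}}{c\sqrt a}\Big)=\int_{(a)}\phi^\pm(\varpi)\,\overline{\rho_\varpi(l)}\,\rho^*_\varpi(\pm h)\,d\varpi.
\end{equation}
Put $\kappa=\kappa_\varpi$. Up to bounded factors independent of $\phi$, the transforms are as follows. For holomorphic $\varpi$, we have $\phi^+=\int J_{\kappa-1}(x)\phi(x)\,dx/x$ and $\phi^-=0$. For the other $\varpi$,
\begin{equation}\label{transforms}
\phi^+=\int_0^\infty\frac{J_{2i\kappa}(x)-J_{-2i\kappa}(x)}{\sinh\pi\kappa}\phi(x)\frac{dx}x,\qquad
\phi^-=\int_0^\infty\frac{I_{2i\kappa}(x)-I_{-2i\kappa}(x)}{\sinh\pi\kappa}\phi(x)\frac{dx}x.
\end{equation}

\emph{The spectral large sieve} \cite[Theorem 2]{DI82b}. For $D,N\ge1$ and complex numbers $b_n$,
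\begin{equation}\label{sieve}
\int_{(a),\ |\kappa_\varpi|\le D}\Big|\sum_{N\le n<2N}b_n\rho_\varpi(\pm n)\Big|^2d\varpi\ll\Big(D^2+\frac{N^{1+\eps}}a\Big)\sum_n|b_n|^2.
\end{equation}
The same bound holds with $\rho^*_\varpi$ in place of $\rho_\varpi$.

\smallskip
\emph{The exceptional spectrum on average over the level} \cite[Theorem 7]{DI82b}. For $A,N,Y\ge1$,
\begin{equation}\label{exceptional}
\sum_{a\le A}\ \sum_{\substack{\varpi\text{ exceptional}\\\text{for }\Gamma_0(a)}}Y^{2\theta_\varpi}\Big|\sum_{n\le N}\rho_\varpi(n)\Big|^2\ll(AN)^\eps\big(A+N+\sqrt{NY}\big)N.
\end{equation}

\subsection{An average with oscillating test functions}

Let $\omega$ be a bump at scale $1$. For $X>0$ and real $\tau$, put $\phi_\tau(x)=x^{i\tau}\omega(x/X)$.

\begin{lemm}\label{spectral}
Let $A,L,H,R\ge1$ and $1/X\ge1$ be at most $T^{O(1)}$, with $L\prec AR$ and $H\prec AR^2$. Let $u,v$ be real numbers with $u,v\prec1$. Let $\lambda_l=L^{-1/4}l^{-1/4+iu}$ for $l$ in a subinterval of $[L,2L)$, and $\lambda_l=0$ otherwise. Let $\beta_h\prec H^{-1/2}$ be supported in $[H,2H)$. Put
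\[
\mathcal K_a(\tau)=\sum_{l,h}\lambda_l\beta_h\sum_{(c,a)=1}\frac{S(l,\pm\bar ah;c)}{c\sqrt a}\,\phi_\tau\Big(\frac{4\pi\sqrt{lh}}{c\sqrt a}\Big).
\]
Then
\[
\frac1R\int_{R\le1+|r|<2R}\ \sum_{a\le A}|\mathcal K_a(2r+v)|\,dr\prec AR^{1/2}+A\Big(\frac L{RA^2X^2}\Big)^\theta.
\]
\end{lemm}

\begin{proof}
We first bound the transforms. Both $J_\nu(x)$ and $I_\nu(x)$ are of the form
\[
\sum_{m\ge0}\frac{(\pm1)^m(x/2)^{2m+\nu}}{m!\,\Gamma(m+1+\nu)}.
\]
We integrate term by term, using $\int x^{s}\phi_\tau(x)\,dx/x=X^{s+i\tau}\,\widetilde\omega(s+i\tau)$. Recall that $X\le1$, and that $|\Gamma(m+1+2i\kappa)|\gg|\kappa|^{1/2}e^{-\pi|\kappa|}$ for real $\kappa$ with $|\kappa|\ge1$. We obtain
\[
\phi_\tau^\pm(\varpi)\prec
\begin{cases}
(1+|\kappa|)^{-1/2}\big((1+|\tau+2\kappa|)^{-B}+(1+|\tau-2\kappa|)^{-B}\big)&\text{if $\kappa$ is a real spectral parameter},\\
\kappa^{-B}(1+|\tau|)^{-B}&\text{if $\varpi$ is holomorphic},\\
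X^{-2\theta_\varpi}(1+|\tau|)^{-B}&\text{if $\varpi$ is exceptional}.
\end{cases}
\]
For $|\kappa|<1/\log T$, these bounds follow from the same computation on the circle $|\kappa|=1/\log T$ and the maximum principle applied to \eqref{transforms}. Consequently,
\begin{equation}\label{averaged}
\frac1R\int_{R\le1+|r|<2R}|\phi^\pm_{2r+v}(\varpi)|\,dr\prec
\begin{cases}
R^{-1}(1+|\kappa|)^{-1/2}(1+|\kappa|/R)^{-10}&\text{if $\varpi$ is not exceptional},\\
R^{-10}X^{-2\theta_\varpi}&\text{if $\varpi$ is exceptional}.
\end{cases}
\end{equation}

Put $\mathcal L_\varpi=\sum_l\overline{\lambda_l}\rho_\varpi(l)$ and $\mathcal H_\varpi=\sum_h\beta_h\rho^*_\varpi(\pm h)$. These do not depend on $r$. By \eqref{kuz}, we have $|\mathcal K_a(\tau)|\le\int_{(a)}|\phi^\pm_\tau(\varpi)\mathcal L_\varpi\mathcal H_\varpi|\,d\varpi$. By the Cauchy--Schwarz inequality and \eqref{sieve}, for $D\ge1$,
\[
\sum_{a\le A}\int_{(a),\ |\kappa_\varpi|\le D}|\mathcal L_\varpi\mathcal H_\varpi|\,d\varpi\prec(AD^2+L)^{1/2}(AD^2+H)^{1/2}\prec A(D+R^{1/2})(D+R).
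\]
In view of \eqref{averaged}, the forms that are not exceptional contribute
\[
\prec A\sum_{D=1,2,4,\dots}R^{-1}D^{-1/2}(1+D/R)^{-10}(D+R^{1/2})(D+R)\prec AR^{1/2}.
\]

For the exceptional forms, take $Y=1+A^2/L$. Partial summation and \eqref{exceptional} give
\[
\sum_{a\le A}\sum_{\varpi\text{ exc.}}Y^{2\theta_\varpi}|\mathcal L_\varpi|^2\prec A+L+\sqrt{LY}\prec AR,
\]
while \eqref{sieve} gives $\sum_{a\le A}\sum_{\varpi\text{ exc.}}|\mathcal H_\varpi|^2\prec A+H\prec AR^2$. Since $X^{-2\theta_\varpi}\le(1+X^{-2}Y^{-1})^\theta Y^{\theta_\varpi}$, these forms contribute
\[
\prec R^{-10}\cdot AR^{3/2}\Big(1+\frac L{A^2X^2}\Big)^\theta,
\]
which is acceptable.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We may assume that $K\gg1$ and $N_5\gg1$, since otherwise both sums vanish.

\medskip
\emph{Step 1: separation of variables.} Insert a bump $V_0(k)$ at scale $K$, equal to $1$ on the range of $k$. Then write
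\[
V_1(n/k^2)=\frac1{2\pi}\int\widetilde V_1(iy)(n/k^2)^{-iy}dy,\qquad f(n/k)=\frac1{2\pi}\int\widetilde f(ir)(n/k)^{-ir}dr.
\]
Up to a negligible error, we can restrict to $|y|\le T^\eps$ and, by \eqref{mellinf}, to dyadic ranges $R\le1+|r|<2R$ with $1\le R\le\Omega T^\eps$. In such a range, $\widetilde f(ir)\ll1/R$. Fix $y$ and $R$, and put $U_0(x)=V_0(x)x^{2iy}$ and $U_j(x)=V_j(x)x^{-iy}$ for $2\le j\le5$. It suffices to prove that the bound of the proposition holds for
\begin{equation}\label{goal}
\frac1R\int_{R\le1+|r|<2R}|\mathcal D(r)|\,dr,\qquad
\mathcal D(r)=\sum_k\frac{U_0(k)}k\sum_{n_2,\dots,n_5}(\psi_1-\psi_0)(n,k)\Big(\frac nk\Big)^{-ir}\prod_{j=2}^5U_j(n_j).
\end{equation}

\medskip
\emph{Step 2: Poisson summation.} Write $n_5=ga$ and $k=gq$, with $(a,q)=1$. Then $\psi_1(n,k)=e(-an_2n_3n_4/q)$, and $\psi_0(n,k)$ is the mean of $e(-bn_2n_3n_4/q)$ over the reduced residues $b$ modulo $q$. Put
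\[
\widehat U_j(\xi)=\int U_j(x)x^{-ir}e(-\xi x)\,dx.
\]
For $(b,q)=1$, Poisson summation modulo $q$ gives
\[
\sum_{n_2,n_3,n_4}e\Big(-\frac{bn_2n_3n_4}q\Big)\prod_{j=2}^4U_j(n_j)n_j^{-ir}=\frac1{q^3}\sum_{\mathbf m\in\ZZ^3}\mathcal C(b;\mathbf m)\prod_{j=2}^4\widehat U_j\Big(\frac{m_j}q\Big),
\]
where
\begin{equation}\label{complete}
\mathcal C(b;\mathbf m)=\sum_{x_2,x_3,x_4\bmod q}e\Big(\frac{m_2x_2+m_3x_3+m_4x_4-bx_2x_3x_4}q\Big)=q\sum_{d\mid(q,m_3,m_4)}d\,S\Big(m_2,\bar b\,\frac{m_3m_4}{d^2};\frac qd\Big).
\end{equation}
To see the last equality, note that the sum over $x_4$ imposes $bx_2x_3\equiv m_4\pmod q$. Write $x_2=dx$, where $d=(x_2,q)$. Then $d\mid m_4$ and $x_3\equiv\bar b\bar x\,m_4/d\pmod{q/d}$. The sum over this class vanishes unless $d\mid m_3$, and the remaining sum over $x$ is a Kloosterman sum.

If $m_2m_3m_4=0$, the Kloosterman sums in \eqref{complete} are Ramanujan sums and do not depend on $b$. These frequencies therefore cancel exactly in $\mathcal D(r)$. For the others, write $q=dc$ and $\mathbf m=(l,dm,dm')$. We get
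\begin{multline}\label{afterpoisson}
\mathcal D(r)=\sum_{g,d}\sum_{(a,d)=1}\sum_{(c,a)=1}\frac{U_5(ga)U_0(gdc)}{gd^2c^3}\Big(\frac{dc}a\Big)^{ir}\sum_{lmm'\ne0}\widehat U_2\Big(\frac l{dc}\Big)\widehat U_3\Big(\frac mc\Big)\widehat U_4\Big(\frac{m'}c\Big)\\
\times\bigg(S(l,\bar amm';c)-\frac{S(l,0;c)S(mm',0;c)}{\varphi(c)}\bigg).
\end{multline}
Here $a\asymp A$ and $c\asymp C$, where $C=K/(gd)$, and $A$ is a constant multiple of $N_5/g$ chosen so that $a\le A$. Note that
\begin{equation}\label{relation}
AN_2N_3N_4\asymp dCT.
\end{equation}
Integration by parts gives $\widehat U_j(\xi)\ll N_j\big(1+N_j|\xi|/(RT^\eps)\big)^{-B}$. So, up to a negligible error, we can restrict \eqref{afterpoisson} to
\begin{equation}\label{ranges}
|l|\le T^{2\eps}\frac{RdC}{N_2},\qquad|m|\le T^{2\eps}\frac{RC}{N_3},\qquad|m'|\le T^{2\eps}\frac{RC}{N_4}.
\end{equation}

For the Ramanujan sums, we use $|S(l,0;c)|\le(l,c)$ and $\sum_{1\le l\le x}(l,c)\le x\,d_2(c)$. Their contribution to \eqref{afterpoisson} is
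\[
\prec\sum_{g,d,a,c}\frac{R^3}{gd\,\varphi(c)}\prec N_5\Omega^3\le T^{1/2}N_5\,\Omega^{1/2},
\]
because $\Omega\le T^{1/5}$. It remains to treat the terms $S(l,\bar amm';c)$.

\medskip
\emph{Step 3: preparation for the Kuznetsov formula.} Fix $g$, $d$ and the signs of $l,m,m'$. Since $S(-l,n;c)=S(l,-n;c)$, we may replace $l$ by $|l|$ and write the Kloosterman sum as $S(l,\pm\bar ah;c)$, with $h=|mm'|$. Split the sums into dyadic ranges $L\le l<2L$ and $H\le h<2H$, and put
\[
X=\frac{\sqrt{LH}}{C\sqrt A},\qquad\Xi=\frac{X^2T}{R^3}.
\]
By \eqref{sizes}, \eqref{relation} and \eqref{ranges},
\begin{equation}\label{conditions}
L\prec\frac{RN_5^{1/2}}g\ll AR,\qquad H\prec\frac{R^2N_5}{g^2}\ll AR^2,\qquad\Xi\prec1.
\end{equation}
In particular $X\le1$.

For $\pm\xi>0$, Mellin inversion gives
\[
\widehat U_j(\xi)=\frac1{2\pi}\int\widetilde U_j(\tfrac34+iu_j)\,\gamma_\pm(u_j+r)\,|\xi|^{-\frac14+i(u_j+r)}du_j,
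\]
where
\[
\gamma_\pm(\tau)=\Gamma(\tfrac14-i\tau)\big(2\pi e^{\pm i\pi/2}\big)^{-\frac14+i\tau}\ll(1+|\tau|)^{-1/4}.
\]
(To justify the interchange of integrals, replace $2\pi i\xi$ by $2\pi i\xi+\delta$ and let $\delta\to0^+$.) We may restrict to $|u_j|\le T^{2\eps}$. Then $\widetilde U_j(\frac34+iu_j)\gamma_\pm(u_j+r)\prec N_j^{3/4}R^{-1/4}$, and this factor does not depend on the variables of summation.

The remaining factors which depend on $r$ combine to
\[
\Big(\frac{dc}a\Big)^{ir}\Big(\frac{lh}{dc^3}\Big)^{ir}=\Big(\frac x{4\pi}\Big)^{2ir},\qquad x=\frac{4\pi\sqrt{lh}}{c\sqrt a}\asymp X.
\]
Thus $r$ enters the sums only through the argument of the test function in \eqref{kuz}.

Insert a factor $\omega(x/X)$, where $\omega$ is a bump at scale $1$, equal to $1$ on the range of $x/X$. Apart from $1/c$, the weight depending on $c$ alone is $U_0(gdc)\,c^{-5/4-i(u_2+u_3+u_4)}$. By Mellin inversion, and up to a negligible error, it is an integral of $c^{-iv}$ over $v\prec1$ against a function which is $O(C^{-5/4})$. Finally, we write $c^{-iv}=x^{iv}(a/16\pi^2lh)^{iv/2}$.

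We take absolute values in the sum over $a$, and drop the condition $(a,d)=1$. The contribution of the ranges under consideration to \eqref{goal} is then, apart from a negligible error,
\[
\prec\Lambda\,\sup_{u_2,u_3,u_4,v}\ \frac1R\int_{R\le1+|r|<2R}\ \sum_{a\le A}|\mathcal K_a(2r+v)|\,dr.
\]
Here $\mathcal K_a$ is as in Lemma \ref{spectral}, with $u=u_2-v/2$ and
\[
\beta_h=H^{-1/4}h^{-1/4-iv/2}\sum_{|m||m'|=h}|m|^{iu_3}|m'|^{iu_4},
\]
the variables $l,m,m'$ being restricted by \eqref{ranges}. The size factor is
\[
\Lambda=\frac{A^{1/2}(LH)^{1/4}(N_2N_3N_4)^{3/4}}{g\,d^{7/4}\,C^{5/4}R^{3/4}}\asymp\frac{T^{1/2}\,\Xi^{1/4}}{gd},
\]
where we used $LH=X^2C^2A$ and \eqref{relation}.

\medskip
\emph{Step 4: conclusion.} By \eqref{conditions}, Lemma \ref{spectral} applies. Since $X^{-2}\le T/\Xi$, the contribution is
\[
\prec\frac{T^{1/2}}{gd}\Big(\Xi^{\frac14}AR^{\frac12}+\Xi^{\frac14-\theta}A^{1-2\theta}(L/R)^\theta\,T^\theta\Big)\prec\frac{T^{1/2}}{gd}\Big(N_5\,\Omega^{\frac12}+T^\theta N_5^{1-\frac{3\theta}2}\Big).
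\]
Summing over $g$, $d$, the signs and the dyadic ranges costs a power of $\log T$. This proves Proposition \ref{key}.\qed

\section{Proof of the formulas for the moments of degree five}\label{sec-proofs}

\subsection{Proof of Theorem \ref{weighted}}

We combine Lemmas \ref{additive} and \ref{model} with Proposition \ref{key}, in which $N_5\ll T^{2/5}$. As $T^{3/5}\Omega^2\le T^{9/10}\Omega^{1/2}$, every box satisfies
\[
I[\bV]-M[\bV]\prec T^{\frac9{10}}\big(\Omega^{\frac12}+T^{\frac{2\theta}5}\big).
\]
By Lemma \ref{local}, the same bound holds for $I(\ba)-M(\ba)$.

For $j=4,5$ and $t\asymp T$, we have
\[
\zeta(\half-\alpha_j-it)=\chi(\half-it)\Big(\frac t{2\pi}\Big)^{\alpha_j}\zeta(\half+\alpha_j+it)\big(1+O(1/T)\big).
\]
Up to an error $\prec T^{5/6}$, the left-hand side in Theorem \ref{weighted} is therefore $I(\ba)$, formed with the $(T,\Omega)$-weight $w(t)(t/2\pi)^{\alpha_4+\alpha_5}$. The corresponding $M(\ba)$ is the stated main term. The theorem follows on rescaling $\eps$.\qed

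\subsection{Proof of Theorem \ref{sharp}}\label{sec-sharp}

Take $\Omega=T^{9/55}$ and $\Delta=T/\Omega=T^{46/55}$. Let $w$ be a $(T,\Omega)$-weight with $0\le w\le1$, equal to $1$ on $[T,2T]$ and supported in $[T-\Delta,2T+\Delta]$. The error in Theorem \ref{weighted}, with $\ba=\mathbf 0$, is $\prec T^{54/55}$.

Let $\mathcal I$ be an interval of length $O(\Delta)$ at height $\asymp T$. Since $\Delta\ge T^{2/3}$, Iwaniec's theorem \cite{Iwa80} gives $\int_{\mathcal I}|\zeta(\frac12+it)|^4dt\prec\Delta$. Heath-Brown's theorem \cite{HB78} gives $\int_{\mathcal I}|\zeta(\frac12+it)|^{12}dt\prec T^2$. By H\"older's inequality,
\begin{equation}\label{edge}
\int_{\mathcal I}|\zeta(\half+it)|^5dt\prec\Delta^{7/8}T^{1/4}=T^{54/55}.
\end{equation}
We can thus replace $w$ by the indicator function of $[T,2T]$, with an error $\prec T^{54/55}$. Summing over dyadic intervals proves the theorem.\qed

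\subsection{Proof of Theorem \ref{gram}}\label{sec-gram}

Keep $\Omega$, $\Delta$ and $w$ as in Section \ref{sec-sharp}. For a $(T,\Omega)$-weight $W$ and $j\in\ZZ$, put
\[
\mathcal J_j(W)=\int W(t)\,\zeta(\half+it)^5e^{2ij\vartheta(t)}dt.
\]
For real $W$, the functional equation gives $\mathcal J_{5-j}(W)=\overline{\mathcal J_j(W)}$. Theorem \ref{weighted} evaluates $\mathcal J_2(W)$. The terms with $j\le1$ are classical, and we recall how they are treated.

Let $Y=(T(1+|j|))^{40}$. Shifting the line in the Mellin integral for $e^{-x}$ to the real part $-1/4$ gives, for $t\asymp T$,
\[
\zeta(\half+it)^5=\sum_{n\ge1}d_5(n)\,n^{-\frac12-it}e^{-n/Y}+O\big((T(1+|j|))^{-3}\big).
\]
If $j\le0$ and $(j,n)\ne(0,1)$, the phase $2j\vartheta(t)-t\log n$ has derivative $\gg1+|j|$ in absolute value, and its $m$th derivative is $O_m(|j|T^{1-m})$ for $m\ge2$. Repeated integration by parts then yields
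\[
\mathcal J_0(W)=\int W(t)\,dt+O(1),\qquad\sum_{j\le-1}|\mathcal J_j(W)|\ll1.
\]
For $j=1$, Lemma \ref{stationary} gives $\mathcal J_1(W)=2\pi\sum_nd_5(n)W(2\pi n)+O(T^\eps\Omega^2)$. We apply Mellin inversion and move to the critical line. By \eqref{mellinf} and the Weyl bound,
\[
\mathcal J_1(W)=\int W(t)\,Q_1\Big(\log\frac t{2\pi}\Big)dt+O\big(T^{\frac12+\eps}\Omega\big),\qquad Q_1(x)=\underset{s=1}{\rm Res}\ \zeta(s)^5e^{(s-1)x}.
\]
Here $Q_1$ is a real polynomial of degree $4$. Taking $W=w$ and using \eqref{edge}, we get $M_{5,0}(T)\ll T$ and $M_{4,1}(T)\ll T\log^4T$. Together with Theorem \ref{sharp} and the binomial formula, this proves \eqref{realpart}.

Now take $W(t)=w(t)\vartheta'(t)/(\pi\log T)$, which is a real $(T,\Omega)$-weight. Poisson summation in the variable $\vartheta(t)/\pi$ gives
\[
\sum_nw(t_n)\,\zeta(\half+it_n)^5=\log T\sum_{j\in\ZZ}\mathcal J_j(W)=2\log T\sum_{j\le2}\re\,\mathcal J_j(W).
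\]
Since $\vartheta'(t)=\frac12\log(t/2\pi)+O(t^{-2})$, the right-hand side equals
\[
\frac1\pi\int w(t)\log\frac t{2\pi}\,\Big(1+Q_1\Big(\log\frac t{2\pi}\Big)+Q\Big(\log\frac t{2\pi}\Big)\Big)dt,
\]
up to an error $\prec T^{54/55}$.

It remains to remove $w$. By \cite[Lemma 7.1]{Ivi03}, for $t\asymp T$,
\[
|\zeta(\half+it)|^5\ll\log T\,\bigg(1+\int_{-\log^2T}^{\log^2T}|\zeta(\half+it+iv)|^5e^{-|v|}dv\bigg).
\]
A unit interval at this height contains $O(\log T)$ Gram points. By \eqref{edge}, the Gram points in $[T-\Delta,T]\cup[2T,2T+\Delta]$ therefore contribute $\prec T^{54/55}$. Summing over dyadic intervals proves the theorem, with $Q^*$ defined by
\[
T\,Q^*(\log T)=\frac1\pi\int_0^T\log\frac t{2\pi}\,\Big(1+Q_1\Big(\log\frac t{2\pi}\Big)+Q\Big(\log\frac t{2\pi}\Big)\Big)dt.
\]
This polynomial has degree $7$ and leading coefficient $\mathfrak c/\pi$.\qed

\begin{thebibliography}{CFKRS05}

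\bibitem[BBLR20]{BBLR20} S. Bettin, H. M. Bui, X. Li and M. Radziwi\l\l, A quadratic divisor problem and moments of the Riemann zeta-function, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem[BK19]{BK19} V. Blomer and R. Khan, Twisted moments of $L$-functions and spectral reciprocity, \emph{Duke Math. J.} 168 (2019).

\bibitem[CFKRS05]{CFKRS05} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, Integral moments of $L$-functions, \emph{Proc. London Math. Soc.} 91 (2005).

\bibitem[CG98]{CG98} J. B. Conrey and A. Ghosh, A conjecture for the sixth power moment of the Riemann zeta-function, \emph{Int. Math. Res. Not.} (1998), no. 15.

\bibitem[CGG98]{CGG98} J. B. Conrey, A. Ghosh and S. M. Gonek, Simple zeros of the Riemann zeta-function, \emph{Proc. London Math. Soc.} 76 (1998).

\bibitem[DN23]{DN23} S. Darses and J. Najnudel, Multiple integral formulas for weighted zeta moments: the case of the sixth moment, arXiv preprint, November 2023.

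\bibitem[DI82a]{DI82a} J.-M. Deshouillers and H. Iwaniec, Power mean values of the Riemann zeta-function, \emph{Mathematika} 29 (1982).

\bibitem[DI82b]{DI82b} J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, \emph{Invent. Math.} 70 (1982), 219--288.

\bibitem[DP26]{DP26} B. Durkan and T. Page, Amplified moments of the Riemann zeta function, arXiv:2606.27323.

\bibitem[dFP26]{dFP26} A. de Faveri and M. Pandey, The sixth moment of the Riemann zeta function, arXiv:2610.01035.

\bibitem[HB78]{HB78} D. R. Heath-Brown, The twelfth power moment of the Riemann zeta-function, \emph{Quart. J. Math.} 29 (1978).

\bibitem[H\"or90]{Hor90} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem[HK26]{HK26} C. Hughes and S. Kim, Moments of characteristic polynomials at random matrix Gram points, arXiv:2610.39856.

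\bibitem[HY10]{HY10} C. P. Hughes and M. P. Young, The twisted fourth moment of the Riemann zeta function, \emph{J. reine angew. Math.} 641 (2010).

\bibitem[Ing26]{Ing26} A. E. Ingham, Mean-value theorems in the theory of the Riemann zeta-function, \emph{Proc. London Math. Soc.} 27 (1926).

\bibitem[Ivi03]{Ivi03} A. Ivi\'c, \emph{The Riemann zeta-function: theory and applications}, Dover, 2003.

\bibitem[Iwa80]{Iwa80} H. Iwaniec, Fourier coefficients of cusp forms and the Riemann zeta-function, \emph{S\'em. Th\'eorie des Nombres de Bordeaux} (1979--80), exp. 18.

\bibitem[KKS13]{KKS13} J. Kalpokas, M. A. Korolev and J. Steuding, Negative values of the Riemann zeta function on the critical line, \emph{Mathematika} 59 (2013).

\bibitem[KSt11]{KSt11} J. Kalpokas and J. Steuding, On the value-distribution of the Riemann zeta-function on the critical line, \emph{Mosc. J. Comb. Number Theory} 1 (2011).

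\bibitem[KS00]{KS00} J. P. Keating and N. C. Snaith, Random matrix theory and $\zeta(1/2+it)$, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem[Kha20]{Kha20} R. Khan, The fifth moment of Hecke $L$-functions in the weight aspect, \emph{Math. Proc. Cambridge Philos. Soc.} 168 (2020).

\bibitem[Kim03]{Kim03} H. H. Kim, Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$, with Appendix 2 by H. H. Kim and P. Sarnak, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[KY21]{KY21} E. M. K\i ral and M. P. Young, The fifth moment of modular $L$-functions, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[Tit34]{Tit34} E. C. Titchmarsh, On van der Corput's method and the zeta-function of Riemann (IV), \emph{Quart. J. Math.} 5 (1934).

\bibitem[Tit86]{Tit86} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

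\bibitem[Wan26]{Wan26} Q. Wang, A sharper lower bound for the sixth moment of the Riemann zeta function, arXiv:2612.15262.

\bibitem[Wat95]{Wat95} N. Watt, Kloosterman sums and a mean value for Dirichlet polynomials, \emph{J. Number Theory} 53 (1995).

\end{thebibliography}

\end{document}
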